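\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[tm]{Definition}
\newtheorem{ex}[tm]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\CM}{\mathscr C}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}

\title{Motivic splittings for projective maps\\ with two-dimensional or abelian-type fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Corti and Hanamura conjectured that the decomposition theorem for a projective map with nonsingular domain comes from a decomposition of relative Chow motives. We prove this, over the complex numbers, for every map whose fibers have dimension at most two, and for every map whose fibers are of abelian type. Nothing is assumed about the target or the discriminant. The relative hard Lefschetz theorem lifts as well, and so do the five splittings of Deligne and de Cataldo. For an arbitrary map, we lift the four outermost perverse direct images. When the defect of semismallness is at most two, the perverse filtration and the five splittings lift canonically. Raising either bound from two to three would prove the Lefschetz standard conjecture for all threefolds.
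\end{abstract}

\tableofcontents

\section{Introduction and main theorems}

Let $X$ be a nonsingular irreducible variety of dimension $n$, let $f:X\to Y$ be projective and surjective, and fix the class $\eta\in\CH^1(X)$ of an $f$-ample line bundle. Varieties are complex, quasi projective and possibly reducible. Chow groups and cohomology have rational coefficients.

The decomposition and relative hard Lefschetz theorems \cite{BBD} give
\begin{equation}\label{dt}
Rf_*\Q_X[n]\cong\bigoplus_{j,Z}\cH^j_Z[-j],
\qquad
\eta^i:\cH^{-i}_Z\xrightarrow{\ \cong\ }\cH^i_Z\quad(i\geq0).
\end{equation}
Here $Z$ runs over the closed irreducible subvarieties of $Y$, and $\cH^j_Z$ is the part with strict support $Z$ of the $j$-th perverse cohomology sheaf $\cH^j$.

The first isomorphism is not canonical. Extending work of Deligne \cite{D94}, de Cataldo \cite{dC} attaches to $\eta$ five splittings
\begin{equation}\label{five}
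\omega_{\rm I},\quad\omega_{\rm II},\quad\phi_{\rm I},\quad\phi_{\rm II},\quad\phi_{\rm III}
\end{equation}
of the perverse filtration on $H^*(X)$, and shows that they respect mixed Hodge structures. For $X$ projective, the Hodge conjecture then predicts that the resulting projectors are algebraic. De Cataldo and Migliorini \cite{dCM15} proved that those of $\phi_{\rm I}$ are absolute Hodge and motivated.

The motivic decomposition conjecture of Corti and Hanamura \cite{CH} is a stronger form of algebraicity. It asks for orthogonal idempotents in the ring $\CH_n(X\times_YX)$, with sum the diagonal, that cut out the summands of (\ref{dt}). In other words, (\ref{dt}) should come from a decomposition of the relative Chow motive $h(X)$. In \cite{CH} this is deduced from the standard conjectures together with Murre's conjectures.

Unconditional cases include surfaces over a point \cite{Mu}, semismall maps \cite{dCM04}, certain modular families \cite{GHM}, the Hitchin system \cite{MSY}, and the universal degeneration of abelian varieties of torus rank at most one \cite{BFIM}. Two lines of work are closest to ours.
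\begin{itemize}
\item M\"uller-Stach and Saito \cite{MS} treat nonconstant maps from threefolds, and flat families of curves. Their Proposition 1.15 also yields, with no extra work, the case $\dim X\times_YX\leq n+1$.
\item Wildeshaus \cite{Wi} constructs intermediate extensions of motives of abelian type, under regularity hypotheses on a stratification. Cavicchi, D\'eglise and Nagel \cite{CDN} use his theory for quadric bundles that are generic or have a normal crossing discriminant.
\end{itemize}

We prove the conjecture under hypotheses that concern only the individual fibers. They cover all elliptic, K3 and abelian surface fibrations with fibers of dimension at most two, all quadric bundles, and toroidal degenerations of abelian varieties of any torus rank. We do not prove the conjecture in general. Its next case already contains the Lefschetz standard conjecture for threefolds (Example \ref{sharp}).

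The method is to study, at the generic point of each $Z$, the intersection form of the fiber as a morphism of ordinary Chow motives. An algebraic generalized inverse of this form gives a cycle that inverts $\eta^i$ on $\cH_Z^i$. If the form factors through a finite-dimensional motive, then taking powers pushes the error terms into a smaller closed subset of $Y$. They are therefore nilpotent and can be removed. The use of finite-dimensionality in such gluing problems is due to Wildeshaus \cite{Wi}, and gluing from generic points appears in the work of Vaish \cite{Va}. Here the motive of the fiber itself need not be finite-dimensional, which is why arbitrary surfaces are allowed.

\subsection{The main theorems}

Let $d_Z$ be the dimension of the general fiber over $Z$, and set
\begin{equation}\label{defect}
r_Z:=\dim Z+2d_Z-n,\qquad r:=\max_Z r_Z=\dim(X\times_YX)-n.
\end{equation}
The number $r$ is the defect of semismallness, and $\cH^j=0$ for $|j|>r$. Since $X$ is irreducible, we have
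\begin{equation}\label{bound}
r_Y=d_Y,\qquad r_Z\leq d_Z-1\quad\text{for }Z\neq Y.
\end{equation}

\begin{defi}\label{dom}
A variety $F$ is \emph{dominated} by a nonsingular projective variety $T$, possibly disconnected, if there is $\Gamma\in\CH_*(T\times F)$ such that $\Gamma_*:\CH_*(T)\to\CH_*(F)$ is surjective. We say that $F$ is
\begin{itemize}
\item \emph{of type B} if $T$ can be chosen to satisfy the Lefschetz standard conjecture;
\item \emph{of type K} if, in addition, the motive of $T$ is finite-dimensional \cite{Ki};
\item \emph{of abelian type} if $T$ can be chosen to be a disjoint union of products of curves.
\end{itemize}
\end{defi}

Abelian type implies type K. See Example \ref{abex} for a supply of such varieties. Below, $\rho$ is the realization of relative Chow motives in $D^b_c(Y)$, and $(1)$ is the Tate twist; see \S\ref{motives}.

\begin{tm}\label{main}
Assume that all fibers of $f$ have dimension at most two, or that all fibers are of abelian type. More generally, assume:
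\begin{quote}
$(*)$ for every closed irreducible $Z\subseteq Y$, either $r_Z\leq1$, or the very general fiber over $Z$ is of type K, or $Z=Y$ and $r_Y=2$.
\end{quote}
Then there is a finite decomposition $h(X)=\bigoplus_{j,Z}M_{j,Z}$ of Chow motives over $Y$ with the following properties, where $M_j:=\bigoplus_ZM_{j,Z}$.
\begin{enumerate}
\item[\rm(i)] $\rho(M_{j,Z})[n]\cong\cH^j_Z[-j]$, and $M_{j,Z}$ vanishes over $Y\setminus Z$.
\item[\rm(ii)] For $i\geq 0$, the components $M_{-i,Z}\to M_{i,Z}(i)$ and $M_{-i}\to M_i(i)$ of $\eta^i$ are isomorphisms.
\item[\rm(iii)] Each of the five splittings {\rm(\ref{five})} is induced by an isomorphism of motives $\bigoplus_jM_j\to h(X)$.
\end{enumerate}
\end{tm}

The next theorem is a relative form of Murre's construction of the Picard and Albanese motives \cite{Mu}. Its parts 2 and 3 apply, for instance, to every map from a fourfold onto a variety of dimension at least two.

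\begin{tm}\label{outer}
Let $f$ be arbitrary.
\begin{enumerate}
\item There is a decomposition $h(X)=R\oplus\bigoplus_{|j|\geq r-1,\,Z}M_{j,Z}$ in which the $M_{j,Z}$ satisfy {\rm(i)} and {\rm(ii)}.
\item Assume that $r\leq2$, or that all fibers have dimension at most three and the general fiber $F$ has $H^2(F,\mathcal O_F)=0$. Then there is a decomposition
\begin{equation}\label{perv}
h(X)=\bigoplus_jM_j,\qquad \rho(M_j)[n]\cong\cH^j[-j],\qquad M_{-i}\cong M_i(i),
\end{equation}
where the last isomorphisms are induced by $\eta^i$, and {\rm(iii)} holds.
\item If $r\leq2$, the filtration $P_kh(X):=\bigoplus_{j\leq k}M_j$ is the same for all decompositions {\rm(\ref{perv})}. The five splittings have canonical lifts to splittings of this filtration, which depend only on $\eta$.
\end{enumerate}
\end{tm}

\begin{tm}\label{hom}
If all fibers of $f$ are of type B, then the conclusions of Theorem {\rm\ref{main}} hold for relative motives modulo homological equivalence.
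\end{tm}

\begin{proof}[Proof of the three theorems]
We assemble the results of \S2, applied to $(M,e)=(h(X),\eta)$. The pairs $(Z,i)$ below are those with $i\geq0$ and $\cH^i_Z\neq0$.

By (\ref{bound}), a map with fibers of dimension at most two satisfies $(*)$. Assume $(*)$, and let $\Sigma$ be the set of all pairs other than $(Y,0)$. If $(Z,i)\in\Sigma$ and $Z'\subseteq Z$, then $r_{Z'}\leq i+1$ or the very general fiber over $Z'$ is of type K. By Propositions \ref{exist} and \ref{nil}, every pair in $\Sigma$ has a Lefschetz cycle with property (N). Proposition \ref{glue} splits off the corresponding summands, and we call the complement $M_{0,Y}$. This gives (i) and (ii), and Proposition \ref{lift} gives (iii). Theorem \ref{main} follows.

For part 1 of Theorem \ref{outer}, argue in the same way with the pairs such that $i\geq r-1$. For part 2, use the pairs with $i\geq1$ and call the complement $M_0$. If $r>2$, then by (\ref{bound}) the only pair not covered by Propositions \ref{exist} and \ref{nil} is $(Y,1)$, with $d_Y=3$. It is treated in Lemma \ref{three}. Part 3 is Proposition \ref{canon}.

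Under the hypothesis of Theorem \ref{hom}, every pair has a Lefschetz cycle by Proposition \ref{exist}. Modulo homological equivalence, that is, modulo the kernel of $\rho$, property (N) is automatic: an endomorphism of a bounded complex that is zero on perverse cohomology is nilpotent. The proofs of Propositions \ref{glue} and \ref{lift} then apply unchanged.
\end{proof}

\section{Lifting the decomposition}

\subsection{Relative Chow motives}\label{motives}

We recall the category $\CM(Y)$ of \cite{CH}. A projective map $g:W\to Y$ with $W$ nonsingular and an integer $a$ define an object $h(W)(a)$. For $W'$ connected,
\begin{equation}\label{homs}
\Hom\big(h(W)(a),h(W')(b)\big)=\CH_{\dim W'+a-b}(W\times_YW').
\end{equation}
Composition is defined by refined intersection, and one adjoins finite sums and images of idempotents. Transposing cycles reverses composition. Composing with the graph of a map is push-forward along that map. We use the same symbol for an arrow and its twists.

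There is an additive functor $\rho:\CM(Y)\to D^b_c(Y)$ with $\rho(h(W)(a))=Rg_*\Q_W[2a]$. It commutes with restriction to open subsets and with direct images under projective maps. For $N$ in $\CM(Y)$, set
\[
\cH^j(N):={}^p\cH^j(\rho(N)[n])=\bigoplus_Z\cH^j_Z(N),\qquad \cH(N):=\bigoplus_j\cH^j(N).
\]
The decomposition by supports exists by the decomposition theorem, and it is functorial. We write $u\equiv v$ if two arrows induce the same map on $\cH$. The map induced on $\cH^j_Z$ is determined over any open set that meets $Z$.

Consider the graded ring $A$ with components
\[
A^k:=\Hom(h(X),h(X)(k))=\CH_{n-k}(X\times_YX).
\]
We view $\eta$ in $A^1$ by means of the diagonal. For $D\subseteq Y$ closed, let $A_D$ be the kernel of restriction to $Y\setminus D$. It is a two-sided ideal, and it consists of the classes of cycles supported over $D$. It acts as zero on $\cH^j_Z$ unless $Z\subseteq D$.

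Call a motive $N$ \emph{conservative} if every endomorphism of $N$ that is invertible on $\cH(N)$ is invertible.

\begin{lm}\label{cons}
{\rm(1)} If every $u\in\End(N)$ with $u\equiv0$ is nilpotent, then $N$ is conservative.

{\rm(2)} Let $N_1,N_2$ be conservative, and suppose that $\cH^j_Z(N_1)$ and $\cH^j_Z(N_2)$ are never both nonzero. Then $N_1\oplus N_2$ is conservative.
\end{lm}

\begin{proof}
(1) The algebra $\End(\cH(N))$ is finite-dimensional. If $\cH(u)$ is invertible, there is thus a polynomial $Q$ with $uQ(u)\equiv1$. Then $uQ(u)$ is unipotent, so $u$ is invertible.

(2) Let $u=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be invertible on $\cH$. We have $b\equiv0$ and $c\equiv0$. Hence $a$ and $d-ca^{-1}b$ are invertible, and so is $u$.
\end{proof}

We use two facts about motives over a point.
\begin{enumerate}
\item[(B)] Let $q:N\to N'$ be an arrow between sums of twists of motives of varieties that satisfy the Lefschetz standard conjecture. Then there is $\mu:N'\to N$ with $q\mu q=q$ in cohomology.
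\item[(K)] Products of curves have finite-dimensional motives, and a homologically trivial endomorphism of a finite-dimensional motive is nilpotent.
\end{enumerate}
Fact (K) is proved in \cite{Ki}. As for (B), the conjecture holds for curves, is stable under products, and implies that homological and numerical equivalence agree \cite{Kl}. The algebra of homological endomorphisms of $N\oplus N'$ is then semisimple \cite{J}, and in a semisimple algebra the equation $q\mu q=q$ is always solvable.

\subsection{Spreading out and domination}

The two lemmas of this section are versions of the argument of Bloch and Srinivas \cite{BS}.

Fix a closed irreducible $Z\subseteq Y$. \emph{Shrinking} means removing from $Y$ a proper closed subset of $Z$. After shrinking, $Z$ is nonsingular, and a cycle class $u$ on a $Z$-scheme has a restriction $u_y$ to each fiber. A \emph{very general} point is one outside a suitable countable union of proper closed subsets.

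\begin{lm}\label{spread}
Fix finitely many projective $Z$-schemes and finitely many cycles on their fiber products, and let $y\in Z$ be very general. Suppose given finitely many nonsingular projective varieties $T$, cycles on products of the $T$ and of the fibers over $y$, and identities of correspondences among these cycles and the fixed ones.

After shrinking, there is a finite \'etale cover $\tau:Z'\to Z$ over which there are smooth projective families in place of the $T$, and relative cycles in place of the new cycles, that satisfy the same identities. An identity given only in cohomology, on a product of the $T$ and of fibers of smooth $Z$-schemes, holds in the cohomology of every fiber over $Z'$.
\end{lm}

\begin{proof}
The fixed data are defined over a countable algebraically closed field $k\subset\C$. Take $y$ over the generic point of the model $Z_k$. The new data, including the rational equivalences, are defined over a finitely generated extension of $k(Z_k)$ inside $\C$. They therefore spread out over an irreducible variety $S$, smooth over $Z$, and are recovered at a point of $S$ over $y$. Cohomological identities propagate from that point to all of $S$, since the families involved are smooth and projective. Now restrict to a locally closed $Z'\subseteq S$ that is \'etale over $Z$, and shrink.
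\end{proof}

We return from $Z'$ to $Z$ by \emph{averaging}, that is, by applying $\tau_*/\deg\tau$. This preserves linear equations whose coefficients and right-hand sides are defined over $Z$. In particular, a cycle class that vanishes on a very general fiber vanishes after shrinking.

\begin{lm}\label{univ}
If $\Gamma$ is as in Definition {\rm\ref{dom}}, then $\Gamma_*:\CH_*(S\times T)\to\CH_*(S\times F)$ is surjective for every variety $S$.
\end{lm}

\begin{proof}
The map is defined because $T$ is nonsingular and projective. It commutes with open restriction and closed push-forward in $S$.

Let $K$ be the function field of a component of $S$. Its algebraic closure is isomorphic to $\C$ over a countable field of definition of $(T,F,\Gamma)$. Thus $\Gamma_*$ is surjective over $\overline K$, and also over $K$, by taking norms. So every class on $S\times F$ agrees with a class in the image over some nonempty open subset of $S$. We conclude by the localization sequence and Noetherian induction.
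\end{proof}

\subsection{The intersection form along a subvariety}\label{form}

Let $V=\coprod_aV_a$ be the disjoint union of projective resolutions of the irreducible components of $f^{-1}(Z)$. After shrinking, $g:V\to Z$ is smooth and $\dim V_y=d_Z$. The map $\nu:V\to X$ and its transpose give arrows
\[
E':=\bigoplus_ah(V_a)(\dim V_a-n)\xrightarrow{\ \nu_*\ }h(X)\xrightarrow{\ \nu^*\ }E:=h(V).
\]
Push-forward along a proper surjection is onto on rational Chow groups. Hence every $\lambda\in A_Z^{-i}$ can be written as
\begin{equation}\label{factor}
\lambda=(\nu\times\nu)_*\mu=\nu_*\,\mu\,\nu^*,\qquad \mu\in\CH_{n+i}(V\times_ZV)=\Hom(E(i),E').
\end{equation}

An arrow $u$ between twists of $E$ and $E'$ restricts to arrows $u_y$ of Chow motives over a point, compatibly with composition. The perverse cohomology sheaves of $E$ and $E'$ are shifted local systems on $Z$. So $u\equiv0$ if and only if $u_y$ is zero in cohomology for one, or equivalently every, $y\in Z$.

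The next lemma is a known consequence of purity; compare \cite{dCM05} and \cite[\S2.1]{MS}.

\begin{lm}\label{pure}
The arrow $\nu^*$ is injective on $\cH_Z^j$, and $\nu_*$ is surjective onto $\cH_Z^j$.
\end{lm}

\begin{proof}
After shrinking, $\cH^j_Z=L[\dim Z]$ for a local system $L$. Then $L[-k]$ is a summand of $Rf_*\Q_X$, where $k=n+j-\dim Z$. The decomposition (\ref{dt}) holds for Hodge modules \cite{Sa}, so $L_y$ is a Hodge substructure of $H^k(f^{-1}(y))$ that is pure of weight $k$. The kernel of $H^k(f^{-1}(y))\to H^k(V_y)$ is $W_{k-1}$, by \cite[8.2.5]{D74}. Thus $L\to R^kg_*\Q_V$ is injective, which is the first assertion. The second is its Verdier dual.
\end{proof}

\begin{lm}\label{proj}
Suppose that the very general fiber over $Z$ is of type B. After shrinking, there is $p\in\End(E')$ with $\nu_*p=\nu_*$, such that every $p_y$ factors through a sum of twists of motives of varieties that satisfy the Lefschetz standard conjecture. For type K, these motives can also be taken to be finite-dimensional.
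\end{lm}

\begin{proof}
Let $F$ be the fiber at a very general $y$, dominated by $(T,\Gamma)$. Lift $\Gamma$ to $\beta\in\CH_*(T\times V_y)$. By Lemma \ref{univ}, there is $\alpha\in\CH_*(V_y\times T)$ such that $\Gamma\circ\alpha$ is the graph of $\nu_y$. That is,
\[
(1\times\nu_y)_*(\beta\circ\alpha)=(1\times\nu_y)_*\Delta\qquad\text{in }\CH_*(V_y\times F).
\]
On each $V_{a,y}\times V_y$, keep only the part of $\beta\circ\alpha$ of dimension $\dim V_{a,y}$. The identity remains true. By (\ref{homs}), the result is an endomorphism of $E'_y$. The homogeneous components of $\alpha$ and $\beta$ factor it through a sum of twists of the motives of the components of $T$.

The Lefschetz standard conjecture and finite-dimensionality for $T$ are each expressed by finitely many cycles and identities. Spread everything out by Lemma \ref{spread}, and let $p$ be the average. Its fiber at any point of $Z$ factors through the sum of the motives attached to the points of $Z'$ above it.
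\end{proof}

For $w\in A^i$, define the \emph{intersection form} of $w$ along $Z$ to be
\begin{equation}\label{q}
q:=\nu^*\,w\,\nu_*:E'\longrightarrow E(i).
\end{equation}
For $w=1$, it is a motivic version of the intersection forms of \cite{dCM05}.

\begin{lm}\label{local}
After shrinking, the following hold.
\begin{enumerate}
\item If $r_Z\leq i+1$, or if the very general fiber over $Z$ is of type B, there is $\mu:E(i)\to E'$ with $q\mu q\equiv q$.
\item If $r_Z\leq i+1$, or if the very general fiber over $Z$ is of type K, every $q_y$ factors through a finite-dimensional motive.
\end{enumerate}
\end{lm}

\begin{proof}
The equation in part 1 is linear in $\mu$. By Lemma \ref{spread} and averaging, it suffices to solve it in the cohomology of a very general fiber.

Suppose that $r_Z\leq i+1$. Polarizable Hodge structures form a semisimple category, so $q_y\mu_yq_y=q_y$ for some map $\mu_y$ of graded Hodge structures. This map is a Hodge class in $H_{2m}(V_y\times V_y)$, where $m=n+i-\dim Z$. We have
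\[
\dim(V_y\times V_y)=2d_Z=r_Z+n-\dim Z\leq m+1.
\]
So $\mu_y$ is algebraic by the Lefschetz theorem on $(1,1)$-classes. This proves part 1.

By (\ref{homs}), each component of the cycle $q_y$ has dimension at most $r_Z-i\leq1$. Thus $q_y$ is a linear combination of correspondences $b_*a^*$, where $a,b:C\to V_y$ and $C$ is a point or a nonsingular projective curve. This proves part 2.

Suppose now that the very general fiber is of type B or K, and take $p$ as in Lemma \ref{proj}. Transposing gives $p^t\nu^*=\nu^*$, so that
\[
q=qp=p^tq.
\]
Part 2 follows. For part 1, let $p_y=\beta\alpha$ be the factorization given by that lemma, and set $q':=\beta^tq_y\beta$. Then
\[
q_y\beta=\alpha^tq',\qquad \beta^tq_y=q'\alpha,\qquad q_y=\alpha^tq'\alpha.
\]
By (B), there is $\mu'$ with $q'\mu'q'=q'$ in cohomology. The cycle $\mu_y:=\beta\mu'\beta^t$ satisfies $q_y\mu_yq_y=\alpha^tq'\mu'q'\alpha=q_y$ in cohomology.
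\end{proof}

\subsection{Lefschetz cycles and nilpotence}\label{lef}

In order to include intersection cohomology later, we work with a pair $(M,e)$ as follows. The motive $M$ is a direct summand of $h(X)$, with projector $\pi$. The arrow $e:M\to M(1)$ induces isomorphisms
\begin{equation}\label{hl}
e^i:\cH^{-i}(M)\xrightarrow{\ \cong\ }\cH^i(M),\qquad i\geq0.
\end{equation}
We view arrows between twists of $M$ as elements of $\pi A\pi$, so that $e^0=\pi$.

\begin{defi}
A \emph{Lefschetz cycle} for $(Z,i)$ is an element of $\pi A_Z^{-i}\pi$ that induces the inverse of $e^i:\cH^{-i}_Z(M)\to\cH^i_Z(M)$.

An element $\lambda\in A^{-i}$ has \emph{property} (N) if $\lambda w$ is nilpotent for every $w\in A^i$ such that $\lambda w\equiv0$.
\end{defi}

Property (N) is preserved by multiplication by $A^0$ on either side. This is clear on the right. On the left, if $a\lambda w\equiv0$, then $(\lambda wa)^2\equiv0$. So $\lambda wa$ is nilpotent, and hence so is $a\lambda w$.

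\begin{pr}\label{exist}
If $r_Z\leq i+1$, or if the very general fiber over $Z$ is of type B, then $(Z,i)$ has a Lefschetz cycle.
\end{pr}

\begin{proof}
Apply part 1 of Lemma \ref{local} to $w=e^i$, and set $\lambda:=\nu_*\mu\nu^*$. Then
\[
\nu^*(e^i\lambda e^i-e^i)\nu_*\equiv0.
\]
By Lemma \ref{pure}, $e^i\lambda e^i$ and $e^i$ agree on every $\cH^j_Z$. Undo the shrinking by taking the closure of a cycle over $Z$ that represents $\lambda$. By (\ref{hl}), $\pi\lambda\pi$ is a Lefschetz cycle.
\end{proof}

We have no control over this closure along the subsets that were removed. The following proposition makes such control unnecessary.

\begin{pr}\label{nil}
Let $D\subseteq Y$ be closed. Assume that, for every closed irreducible $Z\subseteq D$, either $r_Z\leq i+1$ or the very general fiber over $Z$ is of type K. Then every $\lambda\in A_D^{-i}$ has property {\rm(N)}.
\end{pr}

\begin{proof}
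We use Noetherian induction on $D$, the empty case being trivial. Suppose that $\lambda w\equiv0$. Choose a component $Z$ of $D$, remove the other components from $Y$, and shrink as in \S\ref{form}. Write $\lambda=\nu_*\mu\nu^*$ as in (\ref{factor}), let $q$ be the intersection form of $w$, and set $x:=\mu q\in\End(E')$. Then
\begin{equation}\label{powers}
x^2=\mu\,\nu^*w\,(\lambda w)\,\nu_*\equiv0,\qquad
(\lambda w)^m\lambda=\nu_*\,x^m\mu\,\nu^*\quad(m\geq0).
\end{equation}

Let $y$ be very general. By part 2 of Lemma \ref{local}, we can write $x_y=ba$, where $ab$ is an endomorphism of a finite-dimensional motive. The arrow $(ab)^3=ax_y^2b$ is homologically trivial. By (K), $ab$ is nilpotent, so $x_y^m=0$ for some $m$. By Lemma \ref{spread}, $x^m=0$ after shrinking.

In total we have removed from $Y$ a closed subset $D'\subsetneq D$. By (\ref{powers}), the element $\lambda':=(\lambda w)^m\lambda$, formed over the original $Y$, lies in $A_{D'}^{-i}$. It has property (N) by induction. Hence $\lambda'w=(\lambda w)^{m+1}$ is nilpotent.
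\end{proof}

\begin{lm}\label{three}
Let $(M,e)=(h(X),\eta)$. Assume that all fibers have dimension three and that the general fiber $F$ has $H^2(F,\mathcal O_F)=0$. Then $(Y,1)$ has a Lefschetz cycle with property {\rm(N)}.
\end{lm}

\begin{proof}
For $F$ very general, choose a basis of $H^2(F)$ made of divisors $D_a$. Let $(c_{ab})$ be the inverse of the matrix $(\eta\cdot D_a\cdot D_b)$, which exists by hard Lefschetz. The cycle $\sum c_{ab}D_a\times D_b$ inverts $\eta:H^2(F)\to H^4(F)$. Spreading out, averaging and taking the closure give a Lefschetz cycle $\lambda$. Its general fiber is a sum of products of divisors, so it factors through a sum of Tate motives.

If $\lambda w\equiv0$, then (K) and Lemma \ref{spread} show that $(\lambda w)^m\lambda\in A_D^{-1}$ for some $m$ and some closed $D\subsetneq Y$. By (\ref{bound}), $r_Z\leq2$ for all $Z\subseteq D$. Proposition \ref{nil} shows that $(\lambda w)^{m+1}$ is nilpotent.
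\end{proof}

\subsection{A splitting mechanism in $\CM(Y)$}

Consider the finitely many pairs $(Z,i)$ with $i\geq0$ and $\cH_Z^i(M)\neq0$. Order them by
\[
(Z',i')\preceq(Z,i)\quad\Longleftrightarrow\quad Z'\subseteq Z\ \text{ and }\ i'\geq i.
\]

\begin{pr}\label{glue}
Let $\Sigma$ be a set of pairs that contains every pair preceding one of its members. Assume that each member has a Lefschetz cycle with property {\rm(N)}. Then
\[
M=R\oplus\bigoplus_{(Z,|j|)\in\Sigma}M_{j,Z},
\]
where $M_{j,Z}$ is conservative, vanishes over $Y\setminus Z$, and has $\cH(M_{j,Z})=\cH_Z^j(M)$. The sums $M_j:=\bigoplus_ZM_{j,Z}$ are conservative. The components $M_{-i,Z}\to M_{i,Z}(i)$ and $M_{-i}\to M_i(i)$ of $e^i$ are isomorphisms.
\end{pr}

\begin{proof}
\emph{Step 1.} We arrange that the Lefschetz cycle $\lambda$ of $(Z,i)$ acts as zero on $\cH^j_{Z'}(M)$ whenever $(Z',j)\neq(Z,i)$, for $j$ of either sign. Once this holds, $\lambda e^i$ and $e^i\lambda$ induce the projections of $\cH(M)$ onto $\cH^{-i}_Z(M)$ and $\cH^i_Z(M)$.

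Suppose that this has been done for all $(Z',i')\prec(Z,i)$. Adding the corresponding elements, we obtain $\epsilon\in\End(M)$ that induces the projection onto the sum of all their $\cH^{\pm i'}_{Z'}(M)$. Replace $\lambda$ by $(1-\epsilon)\lambda(1-\epsilon)$. This is still a Lefschetz cycle with property (N).

The old $\lambda$ maps $\cH^j_{Z'}(M)$ to $\cH^{j-2i}_{Z'}(M)$, and does so by zero unless $Z'\subseteq Z$. Let $Z'\subseteq Z$. If $j\geq i$ and $(Z',j)\neq(Z,i)$, then $1-\epsilon$ kills the source. If $j<i$, then $j-2i<-i$, and $1-\epsilon$ kills the target. The new $\lambda$ is thus as required.

\emph{Step 2.} Set $x:=\lambda e^i$. We have $x^2-x\equiv0$ and $x^2-x\in\lambda A^i$. By (N), $(x^2-x)^m=0$ for some $m\geq1$. Choose a polynomial $Q(t)$ that is congruent to $0$ modulo $t^m$ and to $1$ modulo $(t-1)^m$. Then $p:=Q(x)$ is idempotent, $p\equiv x$, and $p\in\lambda A^i\subseteq A^0_Z$.

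Let $N_{-i,Z}$ be the image of $p$. It vanishes over $Y\setminus Z$, and its perverse cohomology is $\cH^{-i}_Z(M)$. Its endomorphism ring $pA^0p$ lies in $\lambda A^i$. So it is conservative, by (N) and Lemma \ref{cons}. It comes with an inclusion into $M$ and a projection from $M$.

For $i>0$, set $N_{i,Z}:=N_{-i,Z}(-i)$, and equip it with the arrows
\[
N_{i,Z}\longrightarrow M(-i)\xrightarrow{\ e^i\ }M,
\qquad
M\xrightarrow{\ \lambda\ }M(-i)\longrightarrow N_{i,Z}.
\]
They induce mutually inverse isomorphisms between $\cH(N_{i,Z})$ and $\cH^i_Z(M)$.

\emph{Step 3.} Let $N$ be the sum of all the $N_{j,Z}$. It is conservative by Lemma \ref{cons}, and so is each partial sum. Step 2 gives $u:N\to M$ and $v:M\to N$ with $vu\equiv1$. Hence $vu$ is invertible, and $u$ is a split monomorphism. Let $M_{j,Z}$ be the image of $N_{j,Z}$, and let $R$ be a complement of their sum.

By construction, $M_{i,Z}(i)$ is isomorphic to the conservative motive $M_{-i,Z}$. Any arrow between the two that is invertible on $\cH$ is therefore invertible. By (\ref{hl}), this applies to the component of $e^i$. The same argument applies to $M_{-i}$ and $M_i(i)$.
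\end{proof}

\subsection{The five splittings}\label{fivesec}

The setting of \cite{dC} is a $\Q$-linear Abelian category with an exact autoequivalence $(1)$. One is given a finitely filtered object $(G,P)$ and an arrow $e:G\to G(1)$ that raises $P$ by at most two. The graded arrow $\bar e$ is assumed to induce isomorphisms $\bar e^i:G_{-i}\to G_i(i)$. The output is the five splittings (\ref{five}) of $P$.

Suppose instead that $G=\bigoplus G_j$ is an object of a pseudo-Abelian $\Q$-linear category, filtered by partial sums, with such an $e$. The Yoneda embedding into additive presheaves is fully faithful and has Abelian target. So the five splittings are defined, and they are arrows of the original category.

\begin{lm}\label{funct}
For such $G$, the five splittings commute with every additive functor that is compatible with $(1)$.
\end{lm}

\begin{proof}
We go through the constructions in \cite[\S\S2.2--2.6]{dC}.

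The splitting $\omega_{\rm I}$ is obtained by iterating a formula that uses only sums, compositions, the inverse of some $\bar e^i$, and the kernel of a split epimorphism.

The primitive objects are the kernels of the split epimorphisms $\bar e^{i+1}:G_{-i}\to G_{i+2}(i+1)$. The splitting $\phi_{\rm I}$ is $\sum e^jf_i$. Here $f_i$ is the unique lift to $P_{-i}G$ of the $i$-th primitive object such that $e^sf_i$ vanishes modulo $P_{s-1}$ for all $s>i$.

The splitting $\phi_{\rm III}$ is the unique splitting $\phi$, inducing the identity on graded pieces, such that $(\operatorname{ad}\bar e)^{1-d}$ kills the degree $d$ part of $\phi^{-1}e\phi$ for all $d\leq1$.

Additive functors preserve all these operations and conditions. The splittings $\omega_{\rm II}$ and $\phi_{\rm II}$ are defined by passing to the opposite category, where the same applies.
\end{proof}

\begin{pr}\label{lift}
Let $(M,e)$ be as in \S{\rm\ref{lef}}. Suppose that $M=\bigoplus M_j$, where $\cH(M_j)=\cH^j(M)$, and that $M_{-i}$ is conservative and isomorphic to $M_i(i)$ for all $i>0$. Then each of the five splittings of the perverse filtration on $H^*(Y,\rho(M))$ is induced by an isomorphism $\bigoplus M_j\to M$.
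\end{pr}

\begin{proof}
For $k>j+2$, the component $M_j\to M_k(1)$ of $e$ realizes to an extension of perverse sheaves of negative degree, hence to zero. Deleting these components gives an arrow $e'$ that raises the filtration by at most two, with $\rho(e')=\rho(e)$.

The powers $M_{-i}\to M_i(i)$ of its graded arrow are invertible on $\cH$ by (\ref{hl}), so they are invertible. Thus $(M,e')$ has five splittings. Apply Lemma \ref{funct} to the functor $H^*(Y,\rho(-))$, which takes the filtration by partial sums to the perverse filtration.
\end{proof}

\subsection{The perverse filtration when $r\leq2$}

We use the following result of M\"uller-Stach and Saito \cite[\S1.2, \S1.5 and Proposition 1.15]{MS}. The functor $\rho$ lifts to the bounded derived category of mixed Hodge modules on $Y$. If $\dim X\times_YX\leq n+k+1$, this lift induces a bijection
\begin{equation}\label{ms}
A^{-k}\xrightarrow{\ \cong\ }\Hom_{D^b\mathrm{MHM}(Y)}\big(f_*\Q_X,\,f_*\Q_X(-k)[-2k]\big).
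\end{equation}

\begin{pr}\label{canon}
Assume that $r\leq2$, and let $\bigoplus M_j$ and $\bigoplus M'_j$ be two decompositions as in {\rm(\ref{perv})}. Then
\[
\Hom(M_j,M'_k(a))=0\qquad\text{for }a\geq0\text{ and }k>j+2a.
\]
Consequently, part 3 of Theorem {\rm\ref{outer}} holds.
\end{pr}

\begin{proof}
Set $s:=\max(-j,0)$ and $t:=\max(k,0)$. By (\ref{perv}), the group in question is isomorphic to
\[
\Hom\big(M_{|j|},M'_{-|k|}(a-s-t)\big),
\]
which is a direct summand of $A^{a-s-t}$. Since $s+t\geq k-j\geq2a+1$, we have $a-s-t\leq-1$. By (\ref{ms}), the Hodge realization is injective on our group. It takes values in an extension group of Hodge modules of degree $j-k+2a<0$, which is zero.

The case $a=0$ shows that the two filtrations coincide. The case $a=1$ shows that $\eta$ raises the filtration by at most two. No component of $\eta$ has to be deleted in the proof of Proposition \ref{lift}, so the lifts are the five splittings of the filtered object $(h(X),P,\eta)$ itself.
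\end{proof}

\subsection{Singular domains and examples}

\begin{cor}\label{ih}
Let $g:X\to X_0$ be a projective resolution that satisfies $(*)$. Then $IC_{X_0}\cong\rho(I)[n]$ for a conservative Chow motive $I$ over $X_0$. Up to isomorphism, $I$ does not depend on the choice of such a resolution.

Let $f_0:X_0\to Y$ be projective and surjective, with relatively ample class $\eta_0$. If $f_0g$ also satisfies $(*)$, then the conclusions of Theorem {\rm\ref{main}} hold for $(f_{0*}I,\eta_0)$. In particular, the five splittings of $I\!H^*(X_0)$ are induced by algebraic cycles on $X\times_YX$.
\end{cor}

\begin{proof}
For the map $g$ we have $r_{X_0}=0$, so Proposition \ref{glue} applies to the set of all pairs. Set $I:=M_{0,X_0}$. Given a second resolution, with motive $I'$, the closure of the graph of the birational map gives arrows $I\to I'\to I$. They are mutually inverse on the intersection complex, since this holds over a dense open set. They are isomorphisms because $I$ and $I'$ are conservative.

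Let $M:=f_{0*}I$, and let $e$ be the component of $g^*\eta_0$ on $M$. Then (\ref{hl}) is the relative hard Lefschetz theorem for $IC_{X_0}$, and the proof of Theorem \ref{main} applies to $(M,e)$.
\end{proof}

\begin{ex}\label{abex}
The class of varieties of abelian type is stable under the following operations:
\begin{itemize}
\item taking open subsets and images under proper surjective maps;
\item taking total spaces of vector bundles and of torsors under tori;
\item taking products, by Lemma \ref{univ};
\item joining a closed subset and its open complement.
\end{itemize}
In the first two cases the relevant map of Chow groups is surjective. In the last case, extend $\Gamma$ by closure and use the localization sequence.

The class therefore contains all curves, abelian varieties and toric varieties. It contains all varieties paved by affine spaces, such as quadrics of any rank, and all varieties stratified by torus torsors over abelian varieties.

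Thus Theorem \ref{main} applies to every quadric bundle with nonsingular total space, whatever its discriminant. It also applies to projective toroidal degenerations of abelian varieties with nonsingular total space, of any torus rank. In torus rank one, \cite{BFIM} gives explicit projectors and a multiplicativity statement, which our method does not. Corollary \ref{ih} applies to all surjective projective toric maps, and to all nonconstant projective maps from singular threefolds.
\end{ex}

\begin{ex}
A projective variety is dominated by the disjoint union of resolutions of its components. So the Lefschetz standard conjecture in dimension at most $d$ implies the conclusion of Theorem \ref{hom} for all maps with fibers of dimension at most $d$. The converse is the case where $Y$ is a point.

That conjecture is known for threefolds that are not of general type \cite{Ta}. Hence Theorem \ref{hom} applies unconditionally to every nonconstant map from a fourfold that contracts no divisor of general type to a point.
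\end{ex}

\begin{ex}\label{sharp}
Let $S$ be a connected nonsingular projective threefold, with a very ample line bundle $L$. Let $Y$ be the affine cone over $S$, with vertex $o$, and let $f:X\to Y$ be the blow-up of $o$. Then $n=4$, $r=2$ and $X\times_YX=\Delta\cup(S\times S)$. With $Z=\{o\}$ and $V=S$, the arrow $\nu^*$ identifies $\cH^0_o$ with $H^4(S)$, and $\nu^*\nu_*=-c_1(L)$.

Suppose that some element of $A^0$ acts as the identity on $\cH^0_o$ and as zero on $\cH^0_Y$. The coefficient of $\Delta$ in it must vanish, so it has the form $\nu_*\mu\nu^*$. Then $-\mu$ inverts $c_1(L):H^2(S)\to H^4(S)$. This is the Lefschetz standard conjecture for $S$, the other degrees being known \cite{Kl}.

So allowing arbitrary three-dimensional fibers in Theorem \ref{main}, or splitting $M_0$ by supports whenever $r=2$, would prove that conjecture for all threefolds. So would allowing $r=3$ in part 2 of Theorem \ref{outer}, as the map from $S$ to a point shows.
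\end{ex}

\end{document}
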